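\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\title{A Non-Oblivious 2-Opt Algorithm with Constant Approximation Ratio for Metric TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\len}{len}

\begin{document}
\maketitle

\begin{abstract}
Local search is the standard practical approach to the \textsc{Metric TSP}, but for every fixed $k$ the $k$-Opt algorithm has approximation ratio $n^{\Omega(1)}$. We show that 2-Opt has a \emph{constant} approximation ratio on all metric instances if it compares tours by a different objective function. This function is the sum of the squared edge lengths plus a penalty for every three long edges that end close to each other. The algorithm stops after polynomially many moves for every initial tour and every pivot rule.

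Two lower bounds explain the form of the objective. If tours are compared by length, then every cost-independent neighborhood of polynomial size has ratio $n^{\Omega(1)}$, and a constant ratio requires $2^{n^{\Omega(1)}}$ neighbors. If tours are compared by $\sum_e f(c(e))$ for a nondecreasing function $f$, then $k$-Opt has ratio $\Omega\left(\frac{\log n}{\log\log n}\right)$ for every fixed $k$. The last bound is nearly tight, since 2-Opt with $f(x)=\sqrt{x}$ has ratio $O(\log n)$.
\end{abstract}

{\small\textbf{keywords:} traveling salesman problem; 2-Opt algorithm; non-oblivious local search; approximation algorithm; approximation ratio}

\section{Introduction}
In the traveling salesman problem (TSP) we are given distances between $n$ vertices and look for a shortest tour through all of them. In the \textsc{Metric TSP} the distances obey the triangle inequality. The algorithm of Christofides and Serdyukov \cite{christofides,serdyukov} approximates this problem within a factor of $\frac32$, and Karlin, Klein and Oveis Gharan \cite{kko} were the first to go below that factor. These algorithms build a tour from a spanning tree. The most successful heuristics, such as that of Lin and Kernighan \cite{lk}, work differently: they take some tour and change a few edges at a time.

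The worst-case guarantees for local search are far weaker. The $k$-Opt algorithm exchanges up to $k$ edges as long as this shortens the tour. Chandra, Karloff and Tovey \cite{ckt} proved that its approximation ratio is $\Omega(n^{1/(2k)})$. For $k=2$ the exact ratio is $\sqrt{n/2}$ \cite{hzz}. For fixed $k\geq3$, Zhong \cite{zhong} proved an upper bound of $O(n^{1/k})$, extended it to a version of the Lin-Kernighan algorithm, and showed that it is tight for $k$-Opt under the Erd\H{o}s girth conjecture. This leaves the question whether local search on tours can guarantee a constant factor at all. There are two things one can change.

The first is the neighborhood. Many alternatives to $k$-Opt have been proposed, see \cite{dw}. Neighborhoods whose local optima are always optimal must have exponential size \cite{swb}. Without the triangle inequality, no neighborhood that can be searched in polynomial time has a bounded ratio unless $\mathrm{P}=\mathrm{NP}$ \cite{ps}. Neither result limits the approximation ratio for \textsc{Metric TSP}.

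The second is the function by which tours are compared. Local search with an auxiliary objective is called \emph{non-oblivious} \cite{kmsv}. It has been successful for submodular maximization \cite{fw}, Steiner forest \cite{gross} and Steiner tree \cite{tz}. An unrestricted objective could simply point to a precomputed solution. In the spirit of \cite{kmsv}, we therefore ask for a sum of terms that each involve a bounded number of tour edges. Levin and Yovel \cite{ly} introduced non-oblivious 2-Opt with objectives $\sum_e f(c(e))$. They proved an upper bound of $O(\sqrt n)$ and reported good experimental results for concave powers $f$. To our knowledge, no local search of this kind was known to have a constant ratio for \textsc{Metric TSP}.

\medskip
\noindent\textbf{New results.}
We define an objective $\Phi$ that has one term for every tour edge and one term for every triple of tour edges. Once the unit of length is fixed, a term depends only on $n$ and on the distances between the endpoints of its edges. We call 2-Opt with this objective the \emph{penalized 2-Opt algorithm}; see Section~\ref{sec algorithm}. Our main result is:

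\begin{theorem}\label{main}
There is an absolute constant $C$ such that the penalized 2-Opt algorithm has approximation ratio at most $C$ for \textsc{Metric TSP}. For every initial tour and every pivot rule it stops after $O(n^4\log^2 n)$ moves. The bound $C$ also holds for every tour that is 2-optimal with respect to $\Phi$.
\end{theorem}

Our proof gives $C=10^{34}$. We have not tried to optimize this value, and the algorithm does not compete with the guarantee of Christofides and Serdyukov. The point of the theorem is that the simplest moves, together with a local acceptance rule, remove the dependence on $n$.

The next theorem shows that changing the neighborhood instead of the objective cannot achieve this. As usual, a neighborhood may be arbitrary but does not depend on the distances.

\begin{theorem}\label{neighborhoods}
Suppose that tours are compared by length and that every tour on $n$ vertices has at most $n^k$ neighbors, where the positive integer $k$ may depend on $n$. Then the approximation ratio for \textsc{Metric TSP} is
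\[
\Omega\left(\max\left\{n^{\frac{1}{144k}},\ \frac{\log n}{\log(k\log n)}\right\}\right),
\]
with an absolute implied constant. In particular, a constant ratio requires $2^{n^{\Omega(1)}}$ neighbors.
\end{theorem}

Finally, we determine up to a factor of $O(\log\log n)$ what the objectives of Levin and Yovel can achieve. Let \emph{$(k,f)$-Opt} denote $k$-Opt with the objective $\sum_{e\in T}f(c(e))$.

\begin{theorem}\label{separable}
For every fixed $k$ and every nondecreasing $f$, the approximation ratio of $(k,f)$-Opt on \textsc{Metric TSP} instances with at most $n$ vertices is $\Omega\left(\frac{\log n}{\log\log n}\right)$. The implied constant does not depend on $f$. For $f(x)=\sqrt x$ the ratio of $(2,f)$-Opt is at most $4(1+\ln n)$.
\end{theorem}

So single edges do not suffice for a constant ratio, while triples of edges do. We do not know whether pairs of edges suffice.

\medskip
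\noindent\textbf{Outline of the paper.}
After the preliminaries, Section~\ref{sec outline} explains the ideas behind Theorem~\ref{main}. In Section~\ref{sec neighborhoods} we prove Theorem~\ref{neighborhoods} by hiding the edges of a bad tour at random positions of a larger instance. In Section~\ref{sec separable} we prove Theorem~\ref{separable}, using one of two constructions according to the growth of $f$. Section~\ref{sec upper} contains the proof of Theorem~\ref{main} and can be read independently of Sections~\ref{sec neighborhoods} and~\ref{sec separable}.

\subsection{Preliminaries}
\subsubsection{TSP}
An instance of \textsc{Metric TSP} consists of a set $V$ of $n\geq3$ vertices and symmetric distances $c(u,v)\geq0$ that satisfy the triangle inequality and are not all zero. A \emph{tour} is a Hamiltonian cycle on $V$. We write $c(T)$ for the length of a tour $T$ and $\OPT$ for the minimum length. Tours are oriented arbitrarily, so each tour edge $(a,b)$ has a \emph{tail} $a$ and a \emph{head} $b$. Let $B(v,r):=\{u\in V: c(u,v)\leq r\}$.

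If $Z\subseteq V$ has at least two elements and their pairwise distances are at least $r$, then shortcutting an optimal tour to $Z$ shows that
\begin{equation}\label{packing}
r|Z|\leq\OPT .
\end{equation}

\subsubsection{Local Search}
A \emph{$k$-move} turns a tour into another tour by exchanging at most $k$ edges. A tour is \emph{$k$-optimal} with respect to an objective if no $k$-move decreases that objective. For two vertex-disjoint tour edges $(a,b)$ and $(x,y)$, \emph{the 2-move on these edges} replaces them by $\{a,x\}$ and $\{b,y\}$. The result is always a tour.

A \emph{neighborhood} assigns to each tour $T$ on $\{1,\dots,n\}$ a set $N(T)$ of tours. Its approximation ratio is the supremum of $c(T)/\OPT$ over all metric instances and all tours $T$ such that $N(T)$ contains no shorter tour.

\subsubsection{Penalized 2-Opt Algorithm}\label{sec algorithm}
Scale the instance so that the largest distance is $n$. Then $\OPT\geq2n$. Put
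\[
\beta:=10^4\qquad\text{and}\qquad J:=\lfloor\log_\beta n\rfloor .
\]
The \emph{level} $\lev(e)$ of an edge is $0$ if $c(e)\leq\beta$, and it is $j\geq1$ if $\beta^j<c(e)\leq\beta^{j+1}$. All levels are at most $J$. An \emph{end} of a tour $T$ is a pair $(v,e)$ with $v\in e\in T$. Its level is $\lev(e)$.

\begin{definition}
For $1\leq j\leq J$, a \emph{$j$-conflict} of $T$ is a set of three ends of level at least $j$ whose vertices have pairwise distances at most $\beta^{j-1}$. Let $\chi_j(T)$ be the number of $j$-conflicts and let $w_j:=n^{4(J+1-j)}$. We define
\[
\Phi(T):=\sum_{e\in T}c(e)^2+\sum_{j=1}^{J}w_j\,\chi_j(T).
\]
\end{definition}

An edge of level at least $j$ is longer than $\beta^{j-1}$. Hence the ends in a conflict belong to three different edges, and the penalty is a sum over triples of edges.

\begin{algorithm}[H]
\caption{Penalized 2-Opt Algorithm}
\hspace*{\algorithmicindent}\textbf{Input:} Instance of \textsc{Metric TSP}, scaled as above\\
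\hspace*{\algorithmicindent}\textbf{Output:} Tour $T$
\begin{algorithmic}[1]
\State Let $T$ be any tour
\While{some 2-move turns $T$ into a tour $T'$ with $\Phi(T')\leq(1-n^{-4})\Phi(T)$}
\State Replace $T$ by any such $T'$
\EndWhile
\end{algorithmic}
\end{algorithm}

We call a tour \emph{stable} if it admits no such move. Every tour that is 2-optimal with respect to $\Phi$ is stable. The factor $1-n^{-4}$ is the usual device for bounding the number of iterations.

\subsubsection{Girth}
The \emph{girth} of a graph is the smallest number of edges in a cycle. The lower bounds use the following form of the Erd\H{o}s--Sachs theorem. It follows from \cite[Chapter III, Theorem 1.4$'$]{bollobas} by taking a component of a graph with $2d^{g-1}$ vertices.

\begin{theorem}\label{girth}
For all $d,g\geq3$ there is a connected $d$-regular graph with girth at least $g$ and at most $d^g$ edges.
\end{theorem}

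\section{Outline of the Analysis}\label{sec outline}
A locally optimal tour can be long for two different reasons, and each part of $\Phi$ deals with one of them.

First, many long edges may end in the same small ball. This happens in the high-girth instances of \cite{ckt,zhong}. A 2-move on two such edges produces one very short edge and one edge that may be as long as both old edges together. It need not reduce the length, but it does reduce the penalty. We show that a stable tour has no conflicts (Lemma~\ref{no conflict}). By \eqref{packing}, each level then contributes $O(\OPT)$ to the length of the tour.

Second, the contributions of the $\Theta(\log n)$ levels may add up. This happens in the planar instance of Section~\ref{sec separable}, where edges of many different lengths run parallel to one line of vertices. Here the squares help. A 2-move on a long edge and a short edge near its midpoint creates two edges of about half the length, and so it reduces the sum of squares.

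To use such moves in an arbitrary metric we need midpoints. We call a vertex \emph{flat} at some scale if the vertices around it look like a dense subset of a line. Theorem~\ref{flat theorem} says that the non-flat places have total size $O(\OPT)$ even when we sum over \emph{all} scales. The reason is that at such a place the optimal tour makes a long jump, bends, or passes near another part of itself. Jumps are paid for by their own length. Bends and near passes are paid for by two telescoping sums.

Estimates of this type go back to Jones' analyst's traveling salesman theorem \cite{jones}. The closest result we know is due to David and Schul \cite[Corollary B]{ds}. They prove a finer estimate for curves in doubling metric spaces, with a constant that depends on the doubling constant. Our notion of flatness, and the separate treatment of bent and straight arcs, follow that line of work. We need a bound for all metrics and prove it directly. One of our telescoping sums is a sum of diameters, similar to the potential functions used for light spanners \cite{blw,ls}.

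It remains to bound the edges in flat places. The difficulty is that the move that halves such an edge $e$ may create a conflict. If so, the short edge used in the move ends near an edge of higher level. We pass to that edge and try again. The steps grow geometrically, so we stay close to the starting point until the level is almost that of $e$. On a line, a stable tour has only a few edges of such levels near the midpoint of $e$, and they cannot block all starting points. Hence a much longer edge must end near $e$ (Lemma~\ref{longer edge}). We charge $e$ to this edge and show that no edge is charged more than half of its length.

\section{Lower Bound for Arbitrary Neighborhoods}\label{sec neighborhoods}
In this section we prove Theorem~\ref{neighborhoods}. As in \cite{ckt}, the bad tours come from Eulerian walks. The first lemma is a weighted version of the parity argument used there.

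\begin{definition}
A connected Eulerian graph $G$ with positive integer edge weights $w$ is \emph{$\kappa$-balanced} if in every cycle any set of at most $\kappa$ edges carries at most half of the weight of the cycle.
\end{definition}

For $\kappa\geq1$, every edge of such a graph is a shortest path between its endpoints. A connected Eulerian graph with unit weights and girth at least $2\kappa$ is $\kappa$-balanced. We write $d_G$ for the shortest path distance in $G$.

\begin{lemma}\label{balanced}
If $G$ is $\kappa$-balanced, then every closed walk that misses at most $\kappa$ edges of $G$ has weight at least $w(G)$.
\end{lemma}

\begin{proof}
The edges traversed an odd number of times form a subgraph with even degrees. Since $G$ is Eulerian, so do the remaining edges, and we can partition them into cycles. In each of these cycles the missed edges carry at most half of the weight and all other edges are traversed at least twice.
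\end{proof}

\begin{lemma}\label{padding}
Let $G$ be a simple $9k$-balanced graph of total weight $W>0$ that has a spanning tree of weight $W_0$. If $n\geq16W^8$, then every neighborhood with at most $n^k$ neighbors per tour has approximation ratio at least $\frac{W}{3W_0}$.
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_m$ be the vertex sequence of a Eulerian walk of $G$, with indices modulo $m$. Note that $3\leq m\leq W$. Let $T=(1,2,\dots,n)$ and $p:=\lfloor n/m\rfloor\geq\frac{n}{2m}$. For $a=1,\dots,m$ choose $q_a$ independently and uniformly from $\{(a-1)p+1,\dots,ap\}$. The \emph{block} $V_a$ is the cyclic interval from $q_{a-1}+1$ to $q_a$. Vertices in the same block get distance $0$. For $u\in V_a$ and $v\in V_b$ with $a\neq b$ we set
\[
c(u,v):=m\,d_G(z_a,z_b)+1 .
\]
This is a metric instance with $c(T)=mW+m$. Visiting the blocks along a doubled spanning tree gives $\OPT\leq2mW_0+m\leq3mW_0$. It remains to show that with positive probability no neighbor of $T$ is shorter than $T$.

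Fix a tour $T'$. Call an index $a$ \emph{missed} if $T'$ has no edge between $V_a$ and $V_{a+1}$. Replace each edge of $T'$ between different blocks by a shortest path in $G$, using the edge $\{z_a,z_{a+1}\}$ for an edge between $V_a$ and $V_{a+1}$. This gives a closed walk. Moreover, $T'$ has at least $m$ edges between different blocks. By Lemma~\ref{balanced}, we have $c(T')\geq mW+m$ if at most $9k$ indices are missed. Hence $c(T')<c(T)$ implies:
\begin{enumerate}
\item[(i)] there is a set $A$ of $3k$ missed indices, no two of which are cyclically consecutive;
\item[(ii)] $T'$ has fewer than $c(T)\leq2W^2$ edges between different blocks.
\end{enumerate}

Fix a candidate for $A$ and condition on all $q_b$ with $b\notin A$. For $a\in A$ this determines the interval $I=V_a\cup V_{a+1}$, which is a proper subset of the vertices. Condition (ii) can only hold if fewer than $2W^2$ edges of $T'$ leave $I$. In that case $T'$ induces fewer than $2W^2$ components on $I$. If $a$ is missed, each component lies in $V_a$ or in $V_{a+1}$. Then $q_a$ is the last vertex of its component in the order of $I$, which leaves fewer than $2W^2$ values for $q_a$.

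The variables $q_a$ with $a\in A$ are independent. Summing over $A$, we obtain
\[
\Pr[c(T')<c(T)]\leq m^{3k}\left(\frac{2W^2}{p}\right)^{3k}\leq\left(\frac{4W^4}{n}\right)^{3k}\leq n^{-3k/2}.
\]
A union bound over the at most $n^k$ neighbors of $T$ finishes the proof.
\end{proof}

For large $k$ we need a graph with many different edge weights.

\begin{lemma}\label{skip}
Let $L\geq2$ be even and $q:=36kL$. There is a simple $9k$-balanced graph of total weight $W\leq q^{L+2}$ that has a spanning tree of weight at most $2W/L$.
\end{lemma}

\begin{proof}
The vertices are $0,1,\dots,q^L$. For $0\leq i<L$, \emph{layer} $i$ joins consecutive multiples of $q^i$ by edges of weight $(2L-i)q^i$. The two outer vertices have degree $L$, and all other degrees are even as well. We have $L^2q^L\leq W\leq2L^2q^L\leq q^{L+2}$, and layer $0$ is a spanning tree of weight $2Lq^L$.

Consider a cycle whose highest layer is $i$, and let it contain $t$ edges of that layer. A cycle passes over each unit interval an even number of times. So each of the $tq^i$ unit intervals below these $t$ edges is also covered by an edge of the cycle from a lower layer. In particular $i\geq1$, and the cycle has weight at least $tq^i\bigl(2(2L-i)+1\bigr)$. Any set of at most $9k$ of its edges has weight at most
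\[
tq^i(2L-i)+9k\cdot2Lq^{i-1}=tq^i(2L-i)+\tfrac12q^i ,
\]
which is at most half of this.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{neighborhoods}]
Let $d\geq4$ be the largest even integer with $16d^{144k}\leq n$. Theorem~\ref{girth} with $g=18k$ gives a $9k$-balanced graph with unit weights, $W\leq d^{18k}$ and $W/W_0\geq d/2$. By Lemma~\ref{padding} the ratio is at least $d/6=\Omega(n^{1/(144k)})$.

Let $L\geq2$ be the largest even integer with $16(36kL)^{8(L+2)}\leq n$. By Lemmas~\ref{padding} and~\ref{skip} the ratio is at least $L/6=\Omega\left(\frac{\log n}{\log(k\log n)}\right)$.

If no such $d$ or $L$ exists, the corresponding expression in the theorem is bounded by an absolute constant and there is nothing to prove.
\end{proof}

\section{Lower and Upper Bound for the $(k,f)$-Opt Algorithm}\label{sec separable}
In this section we prove Theorem~\ref{separable}. For the lower bound fix $k\geq2$, a nondecreasing function $f$ and an integer $M\geq20k$. We construct an instance with at most $4M^{3M+1}$ vertices on which $(k,f)$-Opt has ratio at least $\frac{M}{56k}$.

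We first choose lengths at which $f$ is supported from below by a line. Let $x_0:=1$. For $i=1,\dots,M$ let $\mu_i:=Mx_{i-1}$, and let $x_i$ minimize
\[
\frac{f(s)-f(x_{i-1})}{s-\mu_i}
\]
over all integers $s$ with $\mu_i<s\leq M^3x_{i-1}$. Denote the minimum by $\sigma_i\geq0$. As $f$ is nondecreasing,
\begin{equation}\label{support}
f(s)\geq f(x_{i-1})+\sigma_i(s-\mu_i)\qquad\text{for all integers } s\in[x_{i-1},M^3x_{i-1}],
\end{equation}
with equality for $s=x_i$. We distinguish two cases according to the position of $x_i$ in this range.

\subsection{An Instance with High Girth}

\begin{lemma}\label{case A}
If $x_i\leq M^2x_{i-1}$ for some $i$, then $(k,f)$-Opt has ratio at least $M/3$ on an instance with at most $(2M)^{2k}$ vertices.
\end{lemma}

\begin{proof}
Write $x=x_i$ and $y=x_{i-1}$, so that $My<x\leq M^2y$. By Theorem~\ref{girth} there is a connected $2M$-regular graph $G$ with girth at least $2k$ and $m\leq(2M)^{2k}$ edges. It has $m/M$ vertices. Let $z_1,\dots,z_m$ be a Eulerian walk. For distinct $a,b\in\{1,\dots,m\}$ put $c(a,b):=\max\{y,\,x\,d_G(z_a,z_b)\}$. The tour $T=(1,\dots,m)$ has length $mx$, while a doubled spanning tree shows that $\OPT\leq2xm/M+my\leq3mx/M$.

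Suppose that a move replaces $t\leq k$ edges of $T$ by edges of lengths $s_1,\dots,s_t$. Lemma~\ref{balanced} gives $\sum_js_j\geq tx$. The numbers $s_j':=\min\{s_j,kx\}$ still have sum at least $tx$, and they lie in the range of \eqref{support}. Therefore
\[
\sum_jf(s_j)\geq\sum_jf(s_j')\geq t\bigl(f(y)+\sigma_i(x-\mu_i)\bigr)=tf(x),
\]
so the move is not improving.
\end{proof}

\subsection{An Instance with Many Scales}
Now assume that $x_i>M^2x_{i-1}=M\mu_i$ for all $i$. Like the geometric lower bound in \cite{ckt}, our construction places edges of rapidly growing lengths parallel to a line.

Let $\Lambda:=M^{3M+1}\geq Mx_M$. The \emph{base} is the path of unit edges from $(0,0)$ to $(\Lambda,0)$ in the plane. Put $h_0:=0$ and $h_i:=2k\mu_i$. A \emph{bridge of rank $i$} has two \emph{feet} $(p,0)$ and $(p+x_i,0)$. It consists of two vertical paths of $h_i$ unit edges that start at the feet, the \emph{pillars}, and of one edge of length $x_i$ between their tops, the \emph{span}. The span has rank $i$, and all unit edges have rank $0$.

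For $i=M,M-1,\dots,1$ let $\nu_i:=\Lambda/(5kx_i)\geq4$, and mark $\lfloor\nu_i\rfloor$ consecutive cells of length $5kx_i$ on the base, starting at $0$. In every cell whose interior contains no foot of higher rank we place a bridge of rank $i$. Its left foot has distance $2kx_i$ from the left end of the cell. Thus:
\begin{enumerate}
\item[(S)] A bridge of rank $i$ has horizontal distance at least $2kx_i$ from the pillars of all other bridges of rank at least $i$.
\end{enumerate}
There are at most $2\sum_{j>i}\nu_j\leq4\nu_i/M^2$ feet of higher rank, so we place between $\nu_i/2$ and $\nu_i$ bridges of rank $i$. Let $S$ be the total length of the spans and $P$ that of the pillars. Using $h_i\leq2kx_i/M$, we get
\[
\frac{M\Lambda}{10k}\leq S\leq\frac{M\Lambda}{5k}\qquad\text{and}\qquad P\leq\frac{4kS}{M}\leq\Lambda .
\]

Double every base edge that lies below an even number of spans. The resulting multigraph is connected and Eulerian. It has $m\leq2(\Lambda+P)\leq4\Lambda$ edges. Let $z_1,\dots,z_m$ be a Eulerian walk, put $c(a,b):=\max\{1,\lVert z_a-z_b\rVert_1\}$ for $a\neq b$, and let $T=(1,\dots,m)$. The base and the pillars form a spanning tree, so
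\begin{equation}\label{bridge ratio}
\OPT\leq2(\Lambda+P)+m\leq4(\Lambda+P)\leq\frac{56k}{M}S\leq\frac{56k}{M}c(T).
\end{equation}

\begin{lemma}\label{case B}
The tour $T$ is $k$-optimal with respect to $\sum_ef(c(e))$.
\end{lemma}

\begin{proof}
The edges of a $k$-move can be partitioned into closed walks that alternate between removed and added edges. Let $Z$ be one of them. We show that its added edges cost at least as much as its removed edges. Let $i$ be the largest rank of a removed edge in $Z$, and let $\rho_j$ be the number of removed edges of rank at least $j$ in $Z$.

We claim that for $0\leq j\leq i$ at least $\rho_j$ added edges have length at least $x_j$, except possibly when $j=i\geq1$ and $\rho_i=1$. For $j=0$ this holds because all distances are at least $1$. For $j\geq1$, deleting the $\rho_j$ spans cuts $Z$ into $\rho_j$ walks with fewer than $2k$ edges each. Each walk joins endpoints of two different spans of rank at least $j$, or the two endpoints of a span of rank $i>j$. In both cases its length is at least $2kx_j$, by (S) or by $x_i>M^2x_j$. So it contains an edge longer than $x_j$, and this must be an added edge. This proves the claim.

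If the exceptional case does not occur, we can match the removed edges to added edges that are at least as long, and we are done.

So suppose that $Z$ contains exactly one removed span $e$ of rank $i\geq1$. Write $x,y,\mu,\sigma$ for $x_i,x_{i-1},\mu_i,\sigma_i$, and split
\[
f(s)=f(\min\{s,y\})+F(s),\qquad F(s):=f(\max\{s,y\})-f(y)\geq0 .
\]
For the first summand, the claim for $j<i$ again gives a suitable matching. The function $F$ is nondecreasing and vanishes on all removed edges of $Z$ except $e$. It remains to show that $\sum F(s)\geq F(x)$, where $s$ runs over the lengths of the added edges.

This is clear if some added edge has length at least $x$. Otherwise all edges of the walk $Z-e$ are shorter than $x$, so this walk visits a point outside the two pillars of $e$. Such a point has height at most $h_{i-1}\leq h_i/2$, or by (S) it has horizontal distance at least $2kx\geq h_i/2$ from $e$. Hence $Z-e$ has length at least $x+h_i=x+2k\mu$. It has fewer than $2k$ edges, and its removed edges have length at most $y\leq\mu$. Thus $\sum(s-\mu)\geq x$.

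By \eqref{support} and $F\geq0$, we have $F(s)\geq\sigma(s-\mu)$ for all integers $s\leq x$, with equality at $x$. Therefore $\sum F(s)\geq\sigma x\geq F(x)$.
\end{proof}

Choose $M$ maximal with $4M^{3M+1}\leq n$. Then $M=\Theta\left(\frac{\log n}{\log\log n}\right)$, and for large $n$ we have $M\geq20k$ and $(2M)^{2k}\leq n$. The lower bound in Theorem~\ref{separable} follows from Lemma~\ref{case A}, or from Lemma~\ref{case B} and \eqref{bridge ratio}.

\subsection{Upper Bound for the Square Root}
The next lemma completes the proof of Theorem~\ref{separable}. Its last step is the packing argument that Rosenkrantz, Stearns and Lewis used for the nearest neighbor algorithm \cite{rsl}.

\begin{lemma}
If $T$ is 2-optimal with respect to $\sum_e\sqrt{c(e)}$, then $c(T)\leq4(1+\ln n)\OPT$.
\end{lemma}

\begin{proof}
Suppose that the tails of two edges of lengths $\ell\geq\ell'$ have distance $d<\ell'/4$. Then the edges are vertex-disjoint. The 2-move on them adds edges of total cost at most
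\[
\sqrt d+\sqrt{\ell+\ell'+d}<\tfrac12\sqrt{\ell'}+\sqrt{\ell+\tfrac54\ell'}\leq\sqrt{\ell'}+\sqrt\ell ,
\]
a contradiction. Let $\ell_j$ be the length of the $j$th longest edge of $T$. The tails of the $j$ longest edges thus have pairwise distances at least $\ell_j/4$. By \eqref{packing} we get $\ell_j\leq4\,\OPT/j$ for $j\geq2$, and this also holds for $j=1$. Summing over $j$ gives the result.
\end{proof}

\section{Upper Bound for the Penalized 2-Opt Algorithm}\label{sec upper}
In this section we prove Theorem~\ref{main}. The instance is scaled as in Section~\ref{sec algorithm}, and $T$ denotes a stable tour.

\subsection{Conflicts and Running Time}

\begin{lemma}\label{time}
The penalized 2-Opt algorithm stops after $O(n^4\log^2n)$ moves.
\end{lemma}

\begin{proof}
Every tour has length at least $2n$, so $\Phi\geq1$. On the other hand $\Phi\leq n^{O(J+1)}$, so $\ln\Phi=O(\log^2n)$. Each move decreases $\ln\Phi$ by at least $n^{-4}$.
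\end{proof}

A 2-move replaces one end at each of four vertices by a new end at the same vertex. We use this to identify the ends before and after the move. Vertices of ends do not change, so we have:
\begin{enumerate}
\item[(C)] Every $j$-conflict created by a 2-move contains a replaced end whose level has risen from less than $j$ to at least $j$.
\end{enumerate}

\begin{lemma}\label{no conflict}
The tour $T$ has no conflicts. Every 2-move that decreases $\sum_{e\in T}c(e)^2$ by at least $1$ creates a conflict.
\end{lemma}

\begin{proof}
Suppose that $j$ is minimal with $\chi_j(T)>0$. Then $n\geq\beta$. Every tour satisfies $\chi_i\leq\binom{2n}{3}\leq\frac43n^3$ and $\sum_ec(e)^2\leq n^3$, and hence
\[
\sum_ec(e)^2+\sum_{i>j}w_i\chi_i\leq2n^3\cdot\frac{w_j}{n^4}\leq\frac{w_j}{2}.
\]
In particular, $\Phi(T)\leq2n^3w_j$.

Among the three ends of a $j$-conflict there are two tails or two heads. After possibly reversing $T$, we have edges $(a,b)$ and $(x,y)$ of level at least $j$ with $c(a,x)\leq\beta^{j-1}$. Both are longer than $c(a,x)$, so they are vertex-disjoint. Let $T'$ result from the 2-move on them. By (C), this creates no $i$-conflict with $i\leq j$. The chosen conflict disappears, because $\{a,x\}$ has level less than $j$. Thus
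\[
\Phi(T')\leq w_j(\chi_j(T)-1)+\frac{w_j}{2}\leq\Phi(T)-\frac{w_j}{2}\leq\left(1-\frac{1}{4n^3}\right)\Phi(T),
\]
which contradicts stability.

So $T$ has no conflicts and $\Phi(T)\leq n^3$. A decrease of $\Phi$ by at least $1$ would therefore contradict stability, which gives the second statement.
\end{proof}

\subsection{Flat Vertices}
This subsection concerns only the instance and not the tour $T$. Put $K:=2\beta^4$.

\begin{definition}
A vertex $a$ is \emph{$r$-flat} if there is a map $\varphi:B(a,Kr)\to\R$ with $\varphi(a)=0$ such that:
\begin{enumerate}
\item[(F1)] for all $u,v\in B(a,Kr)$, the numbers $|\varphi(u)-\varphi(v)|$ and $c(u,v)$ differ by at most $r$;
\item[(F2)] for every real $z$ with $|z|\leq Kr/2$ there is a vertex $u\in B(a,Kr)$ with $|\varphi(u)-z|\leq r$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{flat theorem}
For each $r\in\{1,\beta,\dots,\beta^J\}$ let $Z_r$ be a set of vertices that are not $r$-flat and have pairwise distances greater than $r$. Then
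\[
\sum_rr|Z_r|\leq8\beta^5\,\OPT .
\]
\end{theorem}

The map $v\mapsto(c(v,u))_{u\in V}$ preserves distances if $\R^V$ carries the maximum norm $\lVert\cdot\rVert$, and we regard the vertices as points of this space. Joining consecutive vertices of an optimal tour $T^*$ by segments gives a closed curve $\gamma$. We parametrize it by arc length on a circle of circumference $\OPT$ and write $\Gamma$ for its image. An \emph{arc} is the image of a closed parameter interval.

The first lemma marks the places where $\gamma$ bends or $T^*$ has a long edge.

\begin{lemma}\label{corners}
For each $s\in\{\beta^j/100:j\geq0\}$ there is a finite set $Y_s$ of parameters such that $\sum_ss|Y_s|\leq6\,\OPT$ and:
\begin{enumerate}
\item[(a)] $Y_s$ contains the parameters of both endpoints of every edge of $T^*$ that is longer than $s$;
\item[(b)] if $t_1\leq t_2\leq t_3$ lie in a proper parameter interval disjoint from $Y_s$, then
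\[
\lVert\gamma(t_1)-\gamma(t_2)\rVert+\lVert\gamma(t_2)-\gamma(t_3)\rVert\leq\lVert\gamma(t_1)-\gamma(t_3)\rVert+3s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a finite, possibly empty, set $P$ of parameters let $\len(P)$ be the length of the closed polygon that visits the corresponding points in cyclic order. Adding parameters does not decrease $\len$, and $\len(P)\leq\OPT$. For $s>0$ define
\[
Q(s):=\max_P\bigl(\len(P)-s|P|\bigr).
\]
Only sets with $|P|\leq\OPT/s$ matter, so by compactness the maximum is attained by some $P_s$. We have $0\leq Q(s)\leq\OPT$. Let $Y_s$ consist of $P_s$ and the parameters required in (a).

In (b) we may assume that $t_1<t_2<t_3$. Add $t_1$ and $t_3$ to $P_s$, and then insert $t_2$ between them. If (b) failed, this would increase $\len$ by more than $3s$, contradicting the choice of $P_s$.

Using $P_s$ as a candidate for $Q(s/\beta)$ gives $Q(s/\beta)-Q(s)\geq\frac12s|P_s|$. This telescopes to $\sum_ss|P_s|\leq2\,\OPT$. The endpoints of an edge $g\in T^*$ contribute at most $2\sum_{s<c(g)}s\leq4c(g)$ to $\sum_ss|Y_s|$.
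\end{proof}

The second lemma detects parts of $\Gamma$ that pass near each other. Let $H(s)$ be the infimum of $\sum_U\diam(U)$ over all finite covers of $\Gamma$ by sets $U$ of diameter at most $s$. The function $H$ is nonincreasing and $0\leq H(s)\leq\OPT$.

\begin{lemma}\label{merge}
Let $\mathcal A$ be a finite family of arcs with pairwise distances greater than $s$. Suppose that $\mathcal A$ is partitioned into $p$ groups and that the union of each group has diameter at most $D$. Then for all $s'\geq D+2s$,
\[
H(s)-H(s')\geq\sum_{A\in\mathcal A}\diam(A)-p(D+2s).
\]
\end{lemma}

\begin{proof}
Take a finite cover of $\Gamma$ by sets of diameter at most $s$. No set meets two arcs of $\mathcal A$. The distance from a suitable point of an arc $A$ maps $A$ onto an interval of length $\diam(A)$, and this map does not increase diameters. So the sets that meet $A$ have total diameter at least $\diam(A)$. For each group, replace all sets that meet one of its arcs by their union, which has diameter at most $D+2s$. The new cover is admissible for $H(s')$, and taking the infimum gives the result.
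\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat theorem}]
For a given $r$ put
\[
s:=r/100,\qquad R:=2Kr,\qquad\Delta_r:=H(s)-H(7R).
\]
Since $7R=2800\beta^4s\leq\beta^5s$, telescoping gives $\sum_r\Delta_r\leq5\,\OPT$.

All values of $r$ are at most $n$, so at most five of them satisfy $R\geq n/2$. By \eqref{packing} and $r\leq\OPT$, each of these has $r|Z_r|\leq\OPT$. From now on let $R<n/2$. As the largest distance is $n$, the curve leaves the ball of radius $R$ around every vertex.

\emph{Step 1: reduction to distant vertices.}
Let $Z'\subseteq Z_r$ be a maximal subset with pairwise distances greater than $3R$. Assign each $z\in Z_r$ to a vertex of $Z'$ within distance $3R$. Follow $\gamma$ from $z$ until it first reaches distance $r/4$ from $z$. The resulting arcs have diameter at least $r/4$ and pairwise distances greater than $r/2$. Group them according to the assignment. Each group has diameter at most $6R+r/2\leq7R-2s$. Lemma~\ref{merge} gives $\Delta_r\geq\frac r4|Z_r|-7R|Z'|$, that is,
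\begin{equation}\label{step one}
r|Z_r|\leq4\Delta_r+56K\,r|Z'| .
\end{equation}

\emph{Step 2: a straight arc misses a nearby vertex.}
For $a\in Z'$ follow $\gamma$ from the parameter $t_a$ of $a$ in both directions until it first reaches distance $R$ from $a$. This gives a proper parameter interval $I_a$ and an arc $A_a$. These arcs are disjoint, so at most $|Y_s|$ of the intervals meet $Y_s$. Let $Z''$ be the set of the remaining $a\in Z'$.

We claim that for each $a\in Z''$ some vertex $u_a\in B(a,Kr)$ has distance greater than $r/4$ from $A_a$. Define $\psi(t):=\pm\lVert\gamma(t)-a\rVert$ on $I_a$, with the sign of $t-t_a$. This function is continuous and has image $[-R,R]$. Lemma~\ref{corners}(b), applied to $t$, $t'$ and $t_a$ in their order, shows that
\begin{equation}\label{psi}
\Bigl|\,|\psi(t)-\psi(t')|-\lVert\gamma(t)-\gamma(t')\rVert\,\Bigr|\leq3s\qquad\text{for all }t,t'\in I_a .
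\end{equation}
Suppose that the claim fails. For each $u\in B(a,Kr)$ choose $t_u\in I_a$ with $\lVert\gamma(t_u)-u\rVert\leq r/4$, keeping $t_a$ for $u=a$. Put $\varphi(u):=\psi(t_u)$. By \eqref{psi}, (F1) holds with error at most $r/2+3s\leq r$.

For (F2) let $|z|\leq Kr/2$ and choose $t\in I_a$ with $\psi(t)=z$. The interval $I_a$ contains the parameter of the vertex $a$. Hence an edge of $T^*$ whose parameter interval contains $t$ has an endpoint with parameter in $I_a$. By Lemma~\ref{corners}(a) this edge has length at most $s$. So some vertex $u$ is within distance $s$ of $\gamma(t)$. It lies in $B(a,Kr)$, and \eqref{psi} gives $|\varphi(u)-z|\leq r/4+4s\leq r$. Thus $a$ is $r$-flat, a contradiction.

\emph{Step 3: counting the straight arcs.}
For $a\in Z''$ follow $\gamma$ from $u_a$ until it first reaches distance $r/8$ from $u_a$, and call this arc $A'_a$. It has diameter at least $r/8$ and distance greater than $r/8$ from $A_a$. By \eqref{psi} we have $\diam(A_a)\geq2R-3s$. Both arcs lie within distance $R$ of $a$, so arcs for different $a$ have distance greater than $R$. Lemma~\ref{merge} with the groups $\{A_a,A'_a\}$ and $D=2R$ gives
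\[
\Delta_r\geq|Z''|\left(\frac r8-5s\right)\geq\frac{r}{20}|Z''| .
\]
Hence $r|Z'|\leq100s|Y_s|+20\Delta_r$. We insert this into \eqref{step one}, sum over $r$ and add the at most five excluded values:
\[
\sum_rr|Z_r|\leq\bigl(5+20+56K(600+100)\bigr)\OPT\leq4\beta K\,\OPT=8\beta^5\,\OPT .\qedhere
\]
\end{proof}

\subsection{Flat Edges}
We return to the stable tour $T$.

\begin{definition}
An edge of $T$ of level $i\geq2$ is \emph{flat} if its tail is $\beta^{i-2}$-flat.
\end{definition}

\begin{corollary}\label{non-flat}
The edges of $T$ that have level at least $2$ and are not flat have total length at most $16\beta^8\,\OPT$.
\end{corollary}

\begin{proof}
For $i\geq2$ put $r:=\beta^{i-2}$. Among the tails of the non-flat edges of level $i$, choose a maximal set $Z_r$ with pairwise distances greater than $r$. Three of these tails within distance $r$ of the same vertex would give an $i$-conflict. So there are at most $2|Z_r|$ such edges, each of length at most $\beta^3r$. Now apply Theorem~\ref{flat theorem}.
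\end{proof}

Near a flat vertex, only few edges of one level can leave a ball.

\begin{lemma}\label{four}
Let $a$ be $r$-flat with $r\geq1$. Let $v$ be a vertex, $j$ a level and $\delta\geq2r$. Then $T$ contains at most four edges of level $j$ that have length at least $4\delta$, one endpoint in $B(v,\delta)$ and both endpoints in $B(a,Kr)$.
\end{lemma}

\begin{proof}
Each such edge has exactly one endpoint $u$ in $B(v,\delta)$. Call its other endpoint $x$. Classify the edge by whether $u$ is its tail or its head, and by the sign of $\varphi(x)-\varphi(u)$. Among five edges, two fall into the same class. Let these be $\{u,x\}$ and $\{u',x'\}$, with lengths $\ell\geq\ell'$. They are vertex-disjoint, and the 2-move on them adds $\{u,u'\}$ and $\{x,x'\}$. We have $c(u,u')\leq2\delta$. By (F1) and the equality of the signs,
\[
c(x,x')\leq\ell-\ell'+2\delta+4r\leq\ell .
\]
Both new edges have level at most $j$, so by (C) the move creates no conflict. But it decreases the sum of squares by at least $\ell'^2-4\delta^2\geq1$. This contradicts Lemma~\ref{no conflict}.
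\end{proof}

The next lemma is the central step of the analysis.

\begin{lemma}\label{longer edge}
Let $e=(a,b)$ be a flat edge of level $i$. Then some edge of $T$ of level at least $i+2$ has an endpoint in $B(a,c(e))$.
\end{lemma}

\begin{proof}
Assume the contrary. Put
\[
\ell:=c(e),\qquad r:=\beta^{i-2},\qquad\tau:=\beta^{i-1},\qquad\delta:=500\tau=\frac{\beta^i}{20}<\frac{\ell}{20}.
\]
Let $\varphi$ witness that $a$ is $r$-flat, and note that $Kr=2\beta^{i+2}$. By (F2) there is a vertex $m$ with $|\varphi(m)-\varphi(b)/2|\leq r$. By (F1), both $c(a,m)$ and $c(b,m)$ are at most $\ell/2+3r\leq0.51\ell$. Hence both are at least $0.49\ell$.

\emph{Step 1: short edges near $m$ are blocked.}
Let $g\in T$ be shorter than $4\delta$ and have an endpoint in $B(m,\delta)$. We show:
\begin{enumerate}
\item[(B)] There are an integer $j$ with $\lev(g)<j\leq i$ and an edge $g'\in T$ with $\lev(g')\geq j$ such that an endpoint of $g'$ is within distance $\beta^{j-1}$ of an endpoint of $g$.
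\end{enumerate}
One endpoint of $g$ is within $0.05\ell$ of $m$ and the other is within $0.25\ell$. Both therefore have distance at least $0.24\ell>\tau$ from $a$ and from $b$. The 2-move on $e$ and $g$ adds edges of lengths at most $0.56\ell$ and $0.76\ell$. Since $0.56^2+0.76^2<0.9$, it decreases the sum of squares by at least $\ell^2/10\geq1$. By Lemma~\ref{no conflict} it creates a $j$-conflict for some $j$.

The new edges have level at most $i$, so the levels of the ends at $a$ and $b$ do not rise. By (C), the conflict contains a replaced end of $g$, and $\lev(g)<j\leq i$. As $\beta^{j-1}\leq\tau$, it contains no end at $a$ or $b$. So at most two of its three ends are replaced ends. A third one belongs to an edge $g'$ as in (B).

\emph{Step 2: a small set of vertices.}
We have $B(m,5\delta)\subseteq B(a,\ell)$. By assumption, every edge of $T$ with an endpoint in this ball has level at most $i+1$. Define three sets.
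\begin{itemize}
\item $X_1$ consists of the vertices in $B(m,5\delta)$ that lie on an edge of $T$ of level at least $i$.
\item $X_2$ consists of the vertices in $B(m,\delta)$ that lie on an edge of $T$ of level $i-1$ and length at least $4\delta$.
\item $X_3$ consists of the vertices $x$ for which $T$ has an edge $\{u,x\}$ of level $i-1$ and length at least $4\tau$ such that $u$ is within distance $\tau$ of $X_1$.
\end{itemize}
All edges occurring here have both endpoints in $B(a,Kr)$, so Lemma~\ref{four} applies. For $X_1$ we use it with radius $5\delta=\beta^i/4$ and the levels $i$ and $i+1$, and get $|X_1|\leq8$. With radius $\delta$ we get $|X_2|\leq4$. With radius $\tau$ around each vertex of $X_1$ we get $|X_3|\leq32$. So $X:=X_1\cup X_2\cup X_3$ has at most $44$ elements.

\emph{Step 3: every $v\in B(m,\delta-4\tau)$ is within distance $8\tau$ of $X$.}
Let $v_0:=v$ and let $g_0$ be an edge of $T$ at $v_0$. As long as $\lev(g_h)\leq i-2$, we apply (B) to $g_h$. This gives an integer $j_h$ and an edge $g_{h+1}$ with an endpoint $v_{h+1}$ such that
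\[
\lev(g_h)<j_h\leq\min\{i,\lev(g_{h+1})\},\qquad c(v_h,v_{h+1})\leq\beta^{\lev(g_h)+1}+\beta^{j_h-1}.
\]
Both exponents on the right are at most $i-1$ and strictly increase with $h$. So all $v_h$ are within distance $2\tau\frac{\beta}{\beta-1}\leq3\tau$ of $v$. They lie in $B(m,\delta-\tau)$, and edges of level at most $i-2$ have length at most $\tau$. Hence (B) is applicable in every step.

The process ends with an edge $g$ of level at least $i-1$ that has an endpoint $v'$ with $c(v,v')\leq3\tau$. If $\lev(g)\geq i$, then $v'\in X_1$. If $\lev(g)=i-1$ and $c(g)\geq4\delta$, then $v'\in X_2$.

In the remaining case we apply (B) once more, necessarily with $j=i$. So an endpoint $u$ of $g$ is within distance $\tau$ of an endpoint of an edge of level at least $i$. The latter vertex has distance at most $(\delta-\tau)+4\delta+\tau=5\delta$ from $m$ and thus belongs to $X_1$. If $u=v'$ or $c(g)<4\tau$, then $v'$ is within distance $5\tau$ of $X_1$. Otherwise $v'\in X_3$. This completes Step 3.

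\emph{Step 4: the contradiction.}
For each integer $q$ with $|q|\leq24$, (F2) gives a vertex whose $\varphi$-value is within $r$ of $\varphi(m)+20q\tau$. By (F1), these $49$ vertices have distance at most $480\tau+2r\leq\delta-4\tau$ from $m$. Their pairwise distances are at least $20\tau-3r>16\tau$. Step 3 now implies $|X|\geq49$, which contradicts Step 2.
\end{proof}

\subsection{Bound on the Length of $T$}

\begin{lemma}\label{flat total}
The flat edges of $T$ have total length at most $\frac12c(T)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{longer edge}, we can charge each flat edge $e$ to an end $(u,g)$ such that $\lev(g)\geq\lev(e)+2$ and $u$ is within distance $c(e)$ of the tail of $e$.

Fix an end $(u,g)$, a level $i\geq2$ and a number $\ell=2^{-p}\beta^{i+1}$, where $p\geq0$ is an integer. Let $E$ be the set of edges of level $i$ with length in $(\ell/2,\ell]$ that are charged to $(u,g)$. We claim that $|E|\leq84$.

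We may assume that $E\neq\emptyset$. Then $\ell>\beta^2r$ for $r:=\beta^{i-2}$. Let $a$ be the tail of an edge in $E$, and let $\varphi$ witness that $a$ is $r$-flat. The vertex $u$ and all endpoints of edges in $E$ lie in $B(a,3\ell)\subseteq B(a,Kr)$. The $\varphi$-values of the tails are within $\ell+r$ of $\varphi(u)$, so they are covered by $21$ intervals of length $\ell/10$. Tails with values in the same interval have distance at most $\ell/10+r\leq\ell/8$. By Lemma~\ref{four} with $\delta=\ell/8$, each interval accounts for at most four edges. This proves the claim.

Summing over $p$, the edges of level $i$ charged to one end have total length at most $168\beta^{i+1}$. An edge $g$ of level $h$ has two ends, so the total length charged to it is at most
\[
336\sum_{i=2}^{h-2}\beta^{i+1}\leq672\,\beta^{h-1}.
\]
If anything is charged to $g$, then $h\geq4$ and $c(g)>\beta^h$, so this is less than $c(g)/2$.
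\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The number of moves is bounded by Lemma~\ref{time}. The output of the algorithm is stable, and so is every tour that is 2-optimal with respect to $\Phi$. In a stable tour $T$, the edges of level at most $1$ have total length at most $\beta^2n\leq\frac12\beta^2\,\OPT$. Together with Corollary~\ref{non-flat} and Lemma~\ref{flat total} this gives
\[
c(T)\leq\tfrac12\beta^2\,\OPT+16\beta^8\,\OPT+\tfrac12c(T).
\]
Hence $c(T)\leq(\beta^2+32\beta^8)\OPT\leq10^{34}\,\OPT$.
\end{proof}

\end{document}
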